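\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title{The manifolds of high dimension that carry robustly transitive
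conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A robustly transitive volume-preserving diffeomorphism has a dominated
splitting, so the tangent bundle of the manifold must be a nontrivial direct
sum. We prove that in high dimension there is no other obstruction. Every
splitting of the tangent bundle into two subbundles, of any ranks, is homotopic
to a dominated splitting of a smooth stably ergodic diffeomorphism. We also
determine the isotopy classes that contain such diffeomorphisms, and show that
they are $C^0$-dense in these classes. The main tool is a pasting lemma for
dominated splittings.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$ with a smooth volume. We
call a map \emph{conservative} if it preserves this volume. A conservative
$C^{1+\alpha}$ diffeomorphism is \emph{robustly transitive} if all conservative
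$C^{1+\alpha}$ diffeomorphisms in some $C^1$-neighborhood of it are transitive.
It is \emph{stably ergodic} if they are all ergodic, which is a stronger
property. An invariant continuous splitting $TM=E\oplus F$ into nonzero
subbundles is \emph{dominated} if some iterate of the derivative expands every
unit vector of $F_x$ at least twice as much as every unit vector of $E_x$.

Arbieto and Matheus~\cite{AM}, building on Bonatti, D\'{\i}az and
Pujals~\cite{BDP}, proved that robust transitivity implies the existence of a
dominated splitting. This is a topological restriction on $M$; it excludes, for
instance, the spheres of even dimension. The subject of this article is the
converse.

\smallskip
{\it Manifolds}

We prove: ``\emph{A closed connected manifold of sufficiently large dimension
carries a robustly transitive conservative diffeomorphism if and only if its
tangent bundle is the sum of two nonzero subbundles. In that case it carries a
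stably ergodic one.}''

The known examples have been built on special manifolds: tori and other
homogeneous spaces, manifolds with Anosov flows, and bundles made from these.
See~\cite{BDV} for a survey, \cite{BV,T} for examples that are not partially
hyperbolic, and~\cite{BGHP} for examples in many mapping classes of
three-manifolds. Gogolev, Ontaneda and Rodriguez Hertz~\cite{GORH} found the
first partially hyperbolic diffeomorphisms of simply connected manifolds. A
conservative partially hyperbolic diffeomorphism can be perturbed to a stably
ergodic one by a theorem of Avila, Crovisier and Wilkinson~\cite{ACW}, but which
manifolds carry one is itself a basic question~\cite[\S 8]{W}; the three-sphere
does not~\cite{BI}. Every closed connected manifold of dimension at least two
carries an ergodic diffeomorphism with nonzero exponents~\cite{DP}, but that
construction makes no claim of robustness.

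Our result includes manifolds such as $S^{4k+1}$ and $S^{2k}\times S^{2k}$, for
large $k$. Their tangent bundles are not sums of three nonzero subbundles, so
they are out of reach of the theory for splittings $E^s\oplus E^c\oplus E^u$.

\smallskip
{\it Splittings and isotopy classes}

The same answer holds in each isotopy class, and the splitting can be
prescribed: ``\emph{In sufficiently large dimension, let $f_0$ be a smooth
conservative diffeomorphism that preserves a splitting of $TM$ up to homotopy.
Then $f_0$ is a $C^0$-limit of smooth stably ergodic diffeomorphisms, isotopic
to $f_0$, with a dominated splitting in the given homotopy class.}'' The precise
statements are Theorems~\ref{t.A} and~\ref{t.B}.

The dimension we need for arbitrary ranks is large, $n\geq 250000$, and we have
not tried to lower it. When one of the bundles is a line, $n\geq30$ is enough.
We say nothing about small dimensions, or about perturbations that do not
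preserve volume.

\smallskip

Section~\ref{s.dense} contains a denseness result for the pullbacks of a
non-integrable distribution. In Section~\ref{s.plugs} we construct the local
models, and in Section~\ref{s.paste} we prove the lemma that pastes them
together. Section~\ref{s.main} states and proves the main theorems.

\subsection{Outline of the proofs}

Let $F^0\subset TM$ have rank $p\leq n/2$. We use small \emph{plugs}
$V\times W\subset M$, where $V$ is a closed manifold with an algebraic flow that
strongly expands a bundle $F$ of rank $p$. The complementary bundle $E$ is very
far from integrable, as in the nilmanifold examples of Borel and
Smale~\cite{Sm,BW}. To reach $p=n/2$ we need a model that embeds in Euclidean
space of dimension less than twice the rank of its expanded bundle. We run the
flow for a long time on the core of each plug and slow it down to the identity
near the boundary. A finite sequence of plugs can be arranged so that every
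orbit enters some core.

Consecutive plugs are joined by a transversality condition, an idea of Bonatti,
Gogolev, Hammerlindl and Potrie~\cite{BGHP}. Since $E$ is non-integrable, we can
achieve transversality by $C^0$-small corrugations, in the spirit of convex
integration~\cite{Gr}. The difficulty lies with orbits that cross several
slow-down regions in a row. The pasting lemma treats them by induction on the
number of crossings, and yields a dominated splitting.

Stable ergodicity needs one more step, because the models expand some directions
of $E$. We add a last family of plugs, run for a much longer time, and interrupt
them with maps that permute the directions of $E$. On most of each unstable
leaf, expansion and contraction then average to a net contraction. Exchanging
directions to lower an exponent goes back to Ma\~n\'e and Bochi~\cite{Bo}; here
it must work for all Gibbs $u$-states at once. The resulting map is mostly
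contracting in the sense of Bonatti and Viana~\cite{BV}, and hence stably
ergodic.

\section{Denseness Result}
\label{s.dense}

Until the main theorems are stated, we fix $1\leq p\leq n/2$, put $q=n-p$, and
assume that
\begin{equation}\label{e.dim}
n\geq 250000\qquad\text{or}\qquad n\geq 15(p+1).
\end{equation}
Diffeomorphisms are $C^\infty$ unless we say otherwise. For an open set
$O\subset M$, let $\cD(O)$ be the group of diffeomorphisms joined to the identity
by a conservative isotopy with compact support in $O$. A map is
\emph{$\eps$-small} if it moves each point by less than $\eps$.

A chart is \emph{conservative} if the volume is a constant multiple of Lebesgue
measure in it. Any chart can be made conservative, locally, by replacing one
coordinate with the integral of the density along that coordinate.

A \emph{plane field} is a continuous field of $p$-planes, and a
\emph{distribution} is a smooth field of $q$-planes. Recall that the subspaces
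complementary to a given one form an affine space. The Lie bracket defines the
curvature $\Lambda^2E\to TM/E$ of a distribution $E$.

\begin{definition}
A function $\theta$ is \emph{adapted} to $E$ at $x$ if $D=E_x\cap\ker d\theta$ is
a hyperplane of $E_x$ and the curvature maps $\Lambda^2D$ onto $T_xM/E_x$. The
distribution is \emph{twisted} at $x$ if it has an adapted function there. It is
\emph{twisted} if this holds at every point.
\end{definition}

Both conditions are $C^1$-open and invariant under diffeomorphisms.

\begin{lemma}\label{l.generic}
Let $(E_s)_{s\in[0,1]}$ be a smooth path of distributions, twisted at the points
of a closed subset of $M\times[0,1]$. An arbitrarily small perturbation, trivial
on that subset, makes it twisted everywhere.
\end{lemma}

\begin{proof}
The curvature at a point depends linearly on the derivative of $E$ and can take
any value. So the $1$-jets that are not twisted lie, locally, in finitely many
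submanifolds of codimension at least $\binom{q-1}{2}-p+1$. This exceeds $n+1$
by~\eqref{e.dim}, and Thom's transversality theorem applies.
\end{proof}

\begin{lemma}\label{l.corr}
Let $(\theta,y)\in\R\times\R^{n-1}$ be a conservative chart on $O$. Suppose that
$E=\ker\alpha$ for an $\R^p$-valued $1$-form $\alpha$, and that $\theta$ is
adapted to $E$ on $O$. For every $a\in C_c^\infty(O,\R^p)$ there are
$h_\eps\in\cD(O)$ such that, uniformly as $\eps\to0$,
\[
h_\eps\to\mathrm{id}\qquad\text{and}\qquad h_\eps^*\alpha\to\alpha+a\,d\theta .
\]
\end{lemma}

\begin{proof}
Take vector fields $e_1,\dots,e_n$ spanning $E\cap\ker d\theta$, and functions
$b_{ij}$ supported in $\supp a$ with $\sum_{i<j}b_{ij}\,d\alpha(e_i,e_j)=a$. Let
$\zeta\in C_c^\infty(O)$ equal $1$ on $\supp a$. Choose distinct positive
integers $\omega_{ij}$ and put
\[
Z(x,t)=\sum_{i<j}\Big(\zeta\cos(\omega_{ij}t)\,e_i
+\frac{2b_{ij}}{\omega_{ij}}\sin(\omega_{ij}t)\,e_j\Big).
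\]
A dot will denote $\partial_t$. The mean of $\frac12d\alpha(Z,\dot Z)$ over a
period is $a$. Since $\alpha$ maps $\ker d\theta$ onto $\R^p$, there is a field
$Z_1(x,t)$ tangent to $\ker d\theta$, compactly supported in $x$, and periodic
with zero mean in $t$, such that
\[
\alpha(\dot Z_1)=a-\tfrac12d\alpha(Z,\dot Z).
\]
Let $P$ be the periodic primitive in $t$ of $Z+\eps Z_1$ with zero mean, and set
$P_\eps(x)=\eps^3P(x,\theta/\eps^2)$. The field
\[
Y=\partial_\theta P_\eps-(\dive_yP_\eps)\,\partial_\theta
\]
has compact support and zero divergence. It has the form
$\eps Z+\eps^2Z_1+\eps^3Z_2$, evaluated at $t=\theta/\eps^2$, where $Z_2(x,t)$
and its derivatives are bounded independently of $\eps$.

Let $Y^s$, $0\leq s\leq1$, be its flow. In the coordinates $(t,y)$ the field $Y$
is $O(\eps)$ in the $C^2$ norm, so $Y^s=\mathrm{id}+sY+O(\eps^2)$ in the $C^1$
norm. In particular $t$ and $y$ move by $O(\eps)$. In the coordinates
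$(\theta,y)$ this reads
\[
DY^s=I+\big(s\eps^{-1}\dot Z+O(1)\big)\otimes d\theta+O(\eps),\qquad
(Y^s)^*d\theta=d\theta+O(\eps).
\]
As $\alpha(Z)=0$, Cartan's formula gives
\[
L_Y\alpha=\big(\alpha(\dot Z_1)+O(\eps)\big)d\theta
+\eps\,\iota_Zd\alpha+O(\eps^2).
\]
Therefore
\[
(Y^s)^*L_Y\alpha=\big(\alpha(\dot Z_1)+s\,d\alpha(Z,\dot Z)\big)d\theta+O(\eps).
\]
Integrating over $s$, we find that $h_\eps=Y^1$ satisfies
$h_\eps^*\alpha=\alpha+a\,d\theta+O(\eps)$.
\end{proof}

\begin{theorem}\label{t.dense}
Let $(E_s)_{s\in[0,1]}$ be a smooth path of distributions, constant outside a
compact subset of an open set $O$, with $E_0$ twisted. For every $\eps>0$ there
is an $\eps$-small $h\in\cD(O)$ such that $h^*E_0$ is $\eps$-close to $E_1$ in
the $C^0$ topology.
\end{theorem}

\begin{proof}
Write $E\rightsquigarrow E'$ if arbitrarily small elements of $\cD(O)$ pull $E$
back arbitrarily $C^0$-close to $E'$. This relation is transitive. Indeed, first
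choose $h'$ with $h'^*E'$ close to $E''$, and then choose $h$ with $h^*E$ so
close to $E'$ that $(hh')^*E$ is still close to $E''$.

By Lemma~\ref{l.generic} we may assume that all $E_s$ are twisted, and that they
agree outside a compact set $Q\subset O$. Fix one of them, $E$. The differentials
of the adapted functions at a point form a nonempty open set, so they contain a
basis. Cover $Q$ by finitely many small open sets $O_i\Subset O$, each with $n$
functions $\theta_{ij}$ that have independent differentials and are adapted to
$E$ on $\overline{O_i}$. We may assume that each $\theta_{ij}$ is the first
coordinate of a conservative chart on $O_i$, and that $TM/E$ is trivial over
$O_i$.

Let $E'$ and $E''$ be $C^1$-close to $E$ and equal to it outside $Q$. Write them
as kernels of forms $\alpha'$ and $\alpha''$ that are $C^1$-close to the
projection $TM\to TM/E$ and equal to it outside $Q$. A partition of unity gives
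$\alpha''-\alpha'=\sum a_{ij}\,d\theta_{ij}$, with $a_{ij}$ small in $C^1$ and
compactly supported in $O_i$. Add these terms to $\alpha'$ one at a time. Each
$\theta_{ij}$ is adapted on $O_i$ to the kernels of all the partial sums, so
Lemma~\ref{l.corr} and transitivity give $E'\rightsquigarrow E''$. Subdividing
$[0,1]$ finely, we obtain $E_0\rightsquigarrow E_1$.
\end{proof}

\begin{corollary}\label{c.trans}
Let $E$ be twisted, and let $B$ be a compact subset of an open set $O$. Let
$(\Phi_s)$ be a homotopy of plane fields such that $\Phi_0$ is transverse to $E$
on $M$, and every $\Phi_s$ is transverse to $E$ outside $B$. Then there are
arbitrarily small $h\in\cD(O)$ such that $h_*\Phi_1$ is transverse to $E$ on $M$.
\end{corollary}

\begin{proof}
Let $\zeta\colon M\to[0,1]$ have compact support in $O$ and equal $1$ on $B$.
Replace $\Phi_s(x)$ with $\Phi_{1-(1-s)\zeta(x)}(x)$. The hypotheses still hold,
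$\Phi_1$ is unchanged, and the homotopy is now constant outside $\supp\zeta$.
Since complements form affine spaces, there is a smooth path $E_s$ transverse to
$\Phi_s$, which equals $E$ for $s=0$ and outside a compact subset of $O$. Apply
Theorem~\ref{t.dense}.
\end{proof}

\section{The Plugs}
\label{s.plugs}

\subsection{Two Algebraic Models}

Let $K$ be a totally real number field of degree $\nu\in\{2,3\}$, with real
embeddings $\sigma_1,\dots,\sigma_\nu$. By Dirichlet's theorem there are a
totally positive unit $u$ and a number $t_0>0$ such that
$\chi_j=t_0^{-1}\log\sigma_j(u)$ lies in $[3,4]$ for all $j<\nu$. Then
$\chi_\nu=-\sum_{j<\nu}\chi_j\leq-3$.

Fix $m\geq2$. For a commutative ring $R$, let $G(R)=R^m\times\Lambda^2R^m$, with
the product
\[
(x,z)(x',z')=(x+x',\,z+z'+x\wedge x').
\]
Then $G(\mathcal O_K)$ is a cocompact lattice in $G(K\otimes\R)=G(\R)^\nu$. It is
invariant under the automorphism $(x,z)\mapsto(ux,u^2z)$. The \emph{model} is the
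suspension, with roof $t_0$, of the induced map of the nilmanifold.

The $j$-th factor $G(\R)$ has $m$ \emph{horizontal} left-invariant fields, of
\emph{weight} $\chi_j$, and $\binom m2$ \emph{central} ones, of weight $2\chi_j$.
Multiply each field of weight $\chi$ by $e^{-\chi t}$, where $t$ is the suspension
coordinate. The resulting fields descend to the model. Together with the
suspension field $\partial_t$, of weight $0$, they form a global frame with the
following properties.
\begin{itemize}
\item The time-$\tau$ map of the flow multiplies a frame field of weight $\chi$
by $e^{\chi\tau}$. It preserves the volume defined by the frame.
\item The brackets of the horizontal fields of the $j$-th factor span the central
fields of that factor. The bracket of $\partial_t$ with a frame field is a
multiple of that field. All other brackets vanish.
\end{itemize}
Let $F$ be spanned by the central fields with $j<\nu$, and let $E$ be spanned by
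the other frame fields. The weights in $F$ lie in $[6,8]$, the weights in $E$ are
at most $4$, and the curvature of $E$ is onto.

The \emph{small model} has $\nu=2$ and $m=2$. Its dimension is $7$, and $F$ has
rank $1$. The \emph{large model} has $\nu=3$ and $m=40$. Its dimension is $2461$,
and $F$ has rank $1560$.

\begin{lemma}\label{l.embed}
The small model embeds in $\R^{15}$, and the large model embeds in $\R^{2710}$,
both with trivial normal bundle.
\end{lemma}

\begin{proof}
Recall that a stably trivial bundle is trivial if its rank exceeds the dimension
of the base. The models are parallelizable, so the first claim follows from
Whitney's theorem.

For the large model, forgetting $z$ gives a projection onto a parallelizable
manifold $B$ of dimension $121$. Keeping a single one of the $780$ components of
$z\in\Lambda^2(K\otimes\R)^{40}$ gives a bundle $Y_l\to B$ with fiber
$\mathbb T^3$ and trivial vertical tangent bundle. The model is the fiber product
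of $Y_1,\dots,Y_{780}$ over $B$. Let $B_l$ be the fiber product of the first $l$
of them. The manifold $B_0=B$ embeds in $\R^{2710}$ with trivial normal bundle.

Suppose that $B_{l-1}$ does too, so that it has a neighborhood
$B_{l-1}\times\R^c$, where $c\geq2710-2458=252$. Since $\dim Y_l=124$, there is
an embedding $\iota\colon Y_l\to\R^c$. Then $(v,y)\mapsto(v,\iota(y))$ embeds
$B_l=B_{l-1}\times_BY_l$ in this neighborhood. Its normal bundle is the pullback
from $Y_l$ of the quotient of $\R^c$ by the image of the vertical tangent bundle.
That quotient is stably trivial of rank $c-3>124$, hence trivial.
\end{proof}

Choose models $V_1,\dots,V_l$ whose bundles $F$ have total rank $p$. If
$n\geq15(p+1)$, use only small models. Otherwise use as many large models as
possible, and at most $1559$ small ones. Let $r_i\in\{15,2710\}$ be the embedding
dimension of $V_i$, and let $r_*=\max r_i$. Then
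\begin{equation}\label{e.room}
r_1+\dots+r_l+r_*\leq n .
\end{equation}
In the second case this holds because the left side is at most $0.87n+26095$.

Let $V=V_1\times\dots\times V_l$, with the product flow $X^\tau$ and its generator
$X$. Let $W\subset\R^{n-\dim V}$ be a product of closed discs and intervals. On
$V\times W$ we use the product frame, giving weight $0$ to the coordinate fields
of $W$. We write $F$ for the sum of the bundles $F$ of the factors, and $E$ for
the span of the other frame fields. The distribution $E$ is twisted, since the
coordinates of $W$ are adapted to it.

\subsection{Plugs and Layers}

Fix a plane field $F^0$ on $M$.

\begin{definition}
A \emph{plug} is an embedded copy of $V\times W$ in $M$ on which the volume is a
constant multiple of the frame volume, and $F$ is homotopic to $F^0$. Its
\emph{fibers} are the sets $V\times\{w\}$. A \emph{core} is a set $V\times W'$,
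with $W'\subset\inte W$ compact. A \emph{layer} is a finite disjoint union of
plugs, and a core of a layer is a union of cores of its plugs.
\end{definition}

The image of a plug under an element of $\cD(M)$ is a plug.

\begin{lemma}\label{l.plug}
In a conservative chart, choose disjoint blocks of coordinates of sizes
$r_1,\dots,r_l$, and regard each remaining coordinate as a block of size one. For
each block take an open cube and a closed cube inside it, so that the product of
the open cubes lies in the chart. Then this product contains a plug with the
following properties. The plug, its fibers and one of its cores are products over
the blocks, and each factor of that core contains the corresponding closed cube
in its interior.
\end{lemma}

\begin{proof}
For a block of size one, take nested intervals, with points as fibers. For the
$i$-th block, Lemma~\ref{l.embed} embeds $P_i=V_i\times(\text{closed disc})$ in
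the open cube. After a compactly supported diffeomorphism of the open cube, the
interior of $P_i$ contains the closed cube. Moser's theorem for manifolds with
boundary~\cite{Ba} lets us reparametrize $P_i$ so that its volume is a constant
multiple of the frame volume. A slightly smaller disc gives the factor of the
core.

It remains to see that $F$, as a map to the Grassmannian of $\R^n$, is
null-homotopic; this is enough because $F^0$ is null-homotopic on the product of
the open cubes. By~\eqref{e.room} there are $r_*$ spare coordinates. The frame of
the $i$-th summand of $F$ is a map from $P_i$ to the Stiefel manifold of frames
in $\R^{r_i}\oplus\R^{r_*}$. This manifold is $(\dim V_i)$-connected, so we can
deform the map to a constant frame in $\R^{r_i}$. Do this for $i=1,\dots,l$ in
turn. During each deformation the other summands stay in their own blocks, so the
sum remains direct.
\end{proof}

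\subsection{A Covering Lemma}

Let $A_1,\dots,A_L$ be layers with cores $C_1,\dots,C_L$. A \emph{$\delta$-chain}
is a sequence $x_1,y_1,\dots,x_L,y_L$ such that $d(y_t,x_{t+1})\leq\delta$, and
such that for each $t$ either $y_t=x_t$ or both points lie in one fiber of $A_t$.
The sequence of layers is \emph{capturing} if, for some $\delta>0$, every
$\delta$-chain has $x_t\in\inte C_t$ for some $t$. By compactness it is enough to
check this for $\delta=0$. The property survives if we enlarge the cores, or move
the layers by sufficiently small diffeomorphisms.

\begin{lemma}\label{l.cover}
There is $L$ such that $M$ has capturing sequences of $L$ layers with plugs of
arbitrarily small diameter.
\end{lemma}

\begin{proof}
We first work in $\R^n$, with infinite periodic layers. Call a coordinate of a
point \emph{$\rho$-thin} if it is within distance $\rho$ of $\Z$. For
$c=0,\dots,n$ put $\rho_c=4^{c-n-2}$.

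Fix $c$ and write $\rho=\rho_c$. For each set $I$ of $c$ coordinates consider the
boxes
\[
[-\rho,\rho]^I\times[4\rho,1-4\rho]^{I^c}\ \subset\
(-2\rho,2\rho)^I\times(3\rho,1-3\rho)^{I^c},
\]
and their integer translates. The outer boxes are pairwise disjoint, as $I$ and
the translation vary. By~\eqref{e.room} we can choose the blocks so that each
lies in $I$ or in $I^c$: fill $I$ until fewer than $r_*$ coordinates are left, or
no block is left, and put the remaining blocks in $I^c$. Lemma~\ref{l.plug} gives
a plug and a core for each pair of boxes. These form the layer with index $c$.

Suppose that $x$ has at least $c$ coordinates that are $\rho$-thin, and that $x$
is not in the interior of the core. Let $y=x$, or let $y$ lie in the fiber of
$x$. We claim that $y$ has at least $c+1$ coordinates that are $4\rho$-thin.

If $x$ has more than $c$ coordinates that are $3\rho$-thin, it lies in no outer
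box, and $y=x$. Otherwise $x$ lies in an outer box whose set $I$ consists of its
$\rho$-thin coordinates. In each block contained in $I$, the point $x$ is in the
interior of the factor of the core. So it fails to be in that interior for some
block contained in $I^c$. The same is true for $y$, because the fibers are
products. Hence $y$ has a $4\rho$-thin coordinate in $I^c$. Since $y$ remains in
the outer box, its coordinates in $I$ are $2\rho$-thin. This proves the claim.

No point has $n+1$ thin coordinates. So the layers with indices $0,\dots,n$
capture every $0$-chain in $\R^n$.

Now cover $M$ by the interiors of finitely many compact sets, each inside a
conservative chart. In each chart take the above $n+1$ layers at a small scale,
keeping the plugs that meet a fixed compact neighborhood of the compact set.
Concatenate these sequences. The number $L$ of layers does not depend on the
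scale, so the diameter of a $0$-chain tends to zero with the scale. At a small
enough scale, each $0$-chain stays in one of the compact sets and is captured by
the layers of that chart.
\end{proof}

\section{The Pasting Lemma}
\label{s.paste}

\subsection{Words}

A \emph{word} of length $S$ consists of the following data, for each
$t\in\Z/S\Z$:
\begin{itemize}
\item a layer $A_t$, and a twisted distribution $E_t$ on $M$ that equals $E$ on
$A_t$;
\item a smooth function $b_t\colon M\to[0,1]$, constant on the fibers and equal
to $1$ outside a compact subset of $\inte A_t$;
\item a conservative diffeomorphism $g_t$, called the \emph{transition}.
\end{itemize}
The \emph{depth} is $d_t=-\log b_t\in[0,\infty]$. Fix a smooth nondecreasing
function $\gamma\leq1$ with $\gamma(s)=s$ for $s\leq0$, and constant for
$s\geq1$. Given \emph{strengths} $N_t\geq1$, put $\tau_t=N_t+\gamma(d_t-N_t)$.
This is a smooth function, and $\tau_t=d_t$ where $d_t\leq N_t$. From now on, the
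constants $C$ do not depend on the strengths. We have
\begin{equation}\label{e.tau}
\|D\tau_t\|\leq Ce^{\tau_t},\qquad \|D^2\tau_t\|\leq Ce^{2\tau_t}.
\end{equation}

Define $H_t(v,w)=(X^{\tau_t(w)}v,w)$ on each plug of $A_t$, and $H_t=\mathrm{id}$
elsewhere. Then $H_t$ belongs to $\cD(M)$, preserves $d_t$ and $E_t$, and
satisfies $\|DH_t\|\leq Ce^{8\tau_t}$. The word defines the diffeomorphism
\[
f=g_SH_S\cdots g_1H_1 .
\]
An \emph{orbit} is a sequence with $y_t=H_t(x_t)$ and $x_{t+1}=g_t(y_t)$ for all
$t\in\Z$. We call $y_t$ \emph{deep} if $d_t(y_t)=\infty$.

Let $\cA_t\to M$ be the bundle of $p$-planes transverse to $E_t$. Its fibers are
affine spaces. Over $A_t$ such a plane is the graph of a linear map
$\Lambda\colon F\to E$, and $DH_t$ acts by
\begin{equation}\label{e.graph}
\Lambda\longmapsto\big(DX^{\tau_t}|_E+X\otimes d\tau_t\big)\,\Lambda\,
\big(DX^{\tau_t}|_F\big)^{-1}.
\end{equation}
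This linear map has norm at most $Ce^{-2\tau_t}$.

\subsection{Pasting}

Suppose that we are given continuous sections $\Phi_t$ of $\cA_t$. Call
$P\in\cA_t(y)$ \emph{safe} if $Dg_t$ maps the whole segment $[\Phi_t(y),P]$ into
$\cA_{t+1}$. The safe planes form an open set. For $\ell\geq0$ consider the
following property of the transitions and sections.
\begin{quote}
$(\mathrm P_\ell)$ Each $\Phi_t(y)$ is safe. Moreover, there are $D,\delta>0$ and
compact sets $\cK_t\subset\cA_t$ of safe planes such that the following holds
whenever all strengths are at least $D$. If $d_t(y_t)\geq D$, and
$P\in\cA_t(y_t)$ is $\delta$-close to $F$, then the image of $P$ at $y_{t+j}$ lies
in $\cK_{t+j}$ for $0\leq j\leq\ell$.
\end{quote}

\begin{theorem}[Pasting Lemma for Dominated Splittings]\label{t.paste}
Suppose that $\Phi_t=F$ on $A_t$, and that $(g_t)_*\Phi_t$ is transverse to
$E_{t+1}$, for every $t$. Then for every $\ell$ there are arbitrarily small
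$h_t\in\cD(\{d_t<\infty\})$ such that the transitions $g_th_t$, with suitable new
sections, satisfy $(\mathrm P_\ell)$.
\end{theorem}

\begin{proof}
The hypothesis gives $(\mathrm P_0)$. We assume $(\mathrm P_\ell)$ and obtain
$(\mathrm P_{\ell+1})$ by one such modification.

By~\eqref{e.graph} there is $T\geq D$ such that, at points of depth at least $T$,
the map $DH_t$ sends $Dg_{t-1}(\cK_{t-1})$ into the $\delta$-neighborhood of $F$.
Here and below, all strengths are at least $T+2$. For a point $y=y_t$, follow its
orbit backward with the old transitions, and put
\[
\bar d(y)=\max_{0\leq j\leq\ell}d_{t-j}(y_{t-j}),\qquad
d^-(y)=d_{t-\ell-1}(y_{t-\ell-1}).
\]
Where $\bar d\leq T+1$, the composition leading from $y_{t-\ell-1}$ to $y_t$ does
not depend on the strengths. We record the following fact.
\begin{quote}
$(*)$ Let $d^-(y)\geq D$, and let $P$ be $\delta$-close to $F$ at $y_{t-\ell-1}$.
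Then the image of $P$ at $y$ lies in $\cA_t$. It lies in $\cK_t$ if
$\bar d(y)\geq T$.
\end{quote}
Indeed, the images up to $y_{t-1}$ lie in the sets $\cK$, which gives the first
claim. At a point of depth at least $T$ among $y_{t-\ell},\dots,y_t$, the image is
again $\delta$-close to $F$. Applying $(\mathrm P_\ell)$ from that point gives the
second claim.

On the compact set $\{\bar d\leq T+1,\ d^-\geq T+1\}$ let $\Psi(y)$ be the image
of $F(y_{t-\ell-1})$. It is a continuous section of $\cA_t$. Consider the open
sets
\[
\Omega_t=\{\bar d<T+1,\ d^->T+1\},\qquad O_t=\Omega_t\cap\{\bar d<T+\tfrac12\}.
\]
Choose a continuous $\zeta\colon M\to[0,1]$ with compact support in $\Omega_t$,
equal to $1$ on $\{\bar d\leq T+\frac12,\ d^-\geq T+2\}$. Put
$\Phi_t'=\Phi_t+\zeta(\Psi-\Phi_t)$. By $(*)$, the linear homotopy from $\Phi_t$
to $\Phi_t'$ is transverse to $g_t^*E_{t+1}$ outside the compact set
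$\supp\zeta\cap\{\bar d\leq T\}\subset O_t$. Corollary~\ref{c.trans} gives an
arbitrarily small $h_t\in\cD(O_t)$ such that $g_t'=g_th_t$ makes $\Phi_t'$
transverse to $E_{t+1}$. We do this for all $t\in\Z/S\Z$ at once.

Over $M\setminus\Omega_t$ the notion of safety has not changed. We claim that
$\Psi$ is safe for the new data over the compact set
\[
Q_t=\{\bar d\leq T+1,\ d^-\geq T+2\}.
\]
If $\bar d\leq T+\frac12$, then $\Psi=\Phi'_t$. Otherwise $g_t'=g_t$ near the
point, $[\Phi'_t,\Psi]\subset[\Phi_t,\Psi]$, and $\Psi\in\cK_t$ by $(*)$. This
proves the claim. Let $\cK_t'$ be the union of the part of $\cK_t$ over
$M\setminus\Omega_t$ with a compact neighborhood of $\Psi(Q_t)$ made of safe
planes.

To verify $(\mathrm P_{\ell+1})$, take $D'=T+2$ and a small $\delta'\leq\delta$.
Start at $y_s$, of depth at least $D'$, with a plane $\delta'$-close to $F$. For
$0\leq j\leq\ell$, the point $y_{s+j}$ of the old orbit has $\bar d\geq T+2$, so
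it is outside $\Omega_{s+j}$. The old and new orbits and planes therefore agree up
to $y_t$, where $t=s+\ell+1$, and the planes before $y_t$ lie in the sets $\cK'$.

If $y_t\notin Q_t$, then $\bar d(y_t)>T+1$, and the last plane lies in $\cK'_t$ by
$(*)$. If $y_t\in Q_t$, the last plane is close to $\Psi(y_t)$, uniformly in $y_t$
and in the strengths. So it lies in $\cK_t'$ if $\delta'$ is small.
\end{proof}

\subsection{The Resulting Splitting}

For a diffeomorphism with a dominated splitting $E_f\oplus F_f$ and $F_f$
uniformly expanded, a \emph{Gibbs $u$-state} is an invariant probability whose
conditional measures on the leaves tangent to $F_f$ are absolutely continuous.
Their densities are determined, up to a constant on each leaf, by the Jacobians
along backward orbits~\cite[\S11.2]{BDV}. We transport the splitting, the leaves
and the measures along the word, from $x_1$ to the points $y_t$.

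\begin{proposition}\label{p.dom}
Assume $(\mathrm P_{2S})$. Assume also that, for all strengths, every orbit has a
deep point among $y_1,\dots,y_S$. If $N=\min N_t$ is large, then $f$ has a
dominated splitting $E_f\oplus F_f$, with $F_f$ uniformly expanded and transverse
to $E_1$. Moreover, uniformly at deep points:
\begin{enumerate}
\item[(a)] $F_f\to F$ as $N\to\infty$;
\item[(b)] the angle between $E_f$ and $F$ is bounded below, independently of the
strengths;
\item[(c)] if $\rho$ is the conditional density of a Gibbs $u$-state, with respect
to the volume that the frame of $TM/E$ induces on the leaves, then the leafwise
derivative of $\log\rho$ tends to $0$ as $N\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consecutive deep points are fewer than $2S$ steps apart. So, for large $N$, a
plane that is $\delta$-close to $F$ at a deep point has all its forward images in
the sets $\cK_t$. It is $\delta$-close to $F$ again at each later deep point.
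Along such a sequence of planes, the action on the Grassmannian has derivative at
most $C$ at each transition, and at most $Ce^{-2\tau_t}$ at each $H_t$. Over $k$
periods the derivative is thus at most $C(Ce^{-2N})^k$.

For any linear isomorphism, the derivative of its action at a $p$-plane has norm
at least $s_{p+1}/s_p$, where $s_1\geq\dots\geq s_n$ are its singular values. So
this ratio decays exponentially for $Df^k$, uniformly on $M$. By the theorem of
Bochi and Gourmelon~\cite[Theorem A]{BG}, this decay is equivalent to the
existence of a dominated splitting $E_f\oplus F_f$ with $F_f$ of rank $p$.

The $\delta$-neighborhood of $F$ at any deep point contains a plane making a
definite angle with $E_f$. Iterating such planes from the distant past shows that
$F_f(y_t)\in\cK_t$. This gives transversality to $E_1$, and~(a) follows
from~\eqref{e.graph}. Vectors in $F_f$ are expanded by at least $C^{-1}$ at each
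transition, and by at least $C^{-1}e^{6\tau_t}$ at each $H_t$. Hence $F_f$ is
uniformly expanded.

Let $P$ be $\delta$-close to $F$ at a deep point. The forward images of the
segment $[P,F_f]$ have length tending to zero, so $P\cap E_f=0$. As this holds for
every such $P$, we get~(b).

For~(c), extend the frame volume of $TM/E_t$ smoothly from $A_t$ to $M$. Let
$\beta$ be the sum of the norms of the leafwise derivatives of $F_f$ and of
$\log\rho$. For fixed strengths, $\beta$ is bounded. A transition changes $\beta$
to at most $C(\beta+1)$. For $H_t$, the coefficients of~\eqref{e.graph} have
derivatives $O(e^{\tau_t})$ by~\eqref{e.tau}. So does the logarithm of the
leafwise Jacobian, which is a constant multiple of $\tau_t$. Since the leaf is
expanded by at least $C^{-1}e^{6\tau_t}$, the map $H_t$ changes $\beta$ to at most
$Ce^{-5\tau_t}(\beta+1)$. Each period contains a deep point, so
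$\sup\beta\leq Ce^{-5N}\sup\beta+C$. Hence $\sup\beta\leq2C$ for large $N$, and
$\beta=O(e^{-5N})$ at deep points.
\end{proof}

\section{Robustly Transitive Conservative Diffeomorphisms}
\label{s.main}

We can now state the main results. Homotopies of subbundles are understood among
subbundles of $TM$.

\begin{maintheorem}\label{t.A}
Let $M$ be a closed connected manifold of dimension $n\geq250000$, and let $f_0$
be a smooth conservative diffeomorphism. The following are equivalent.
\begin{enumerate}
\item Some subbundle $F^0\subset TM$, with $0<\operatorname{rank}F^0<n$, is
homotopic to $(f_0)_*F^0$.
\item $f_0$ is isotopic to a robustly transitive conservative diffeomorphism.
\item $f_0$ is a $C^0$-limit of smooth stably ergodic diffeomorphisms isotopic to
$f_0$.
\end{enumerate}
In particular, $M$ carries a robustly transitive conservative diffeomorphism, or a
stably ergodic one, if and only if $TM$ is the sum of two nonzero subbundles.
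\end{maintheorem}

\begin{maintheorem}\label{t.B}
Let $M$ be a closed connected $n$-manifold, and let $F^0\subset TM$ be a subbundle
of rank $p$, with $0<p<n$. Suppose that $n\geq250000$, or that
$n\geq15(\min\{p,n-p\}+1)$. Let $f_0$ be a smooth conservative diffeomorphism such
that $(f_0)_*F^0$ is homotopic to $F^0$. Then $f_0$ is a $C^0$-limit of smooth
stably ergodic diffeomorphisms $f$, isotopic to $f_0$, each with a dominated
splitting $E_f\oplus F_f$ such that $F_f$ is homotopic to $F^0$.
\end{maintheorem}

Take $p=1$ and $f_0=\mathrm{id}$. Since the tangent bundle of an even sphere does
not split, we obtain:

\begin{corollary}
Every closed connected manifold of dimension $n\geq30$ with zero Euler
characteristic carries a smooth stably ergodic diffeomorphism. For $n\geq30$, the
sphere $S^n$ carries a robustly transitive conservative diffeomorphism if and only
if $n$ is odd.
\end{corollary}

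\subsection{Some Lemmas}

We return to the setting $p\leq n/2$ of the previous sections. The following facts
about Gibbs $u$-states are known.

\begin{theorem}\label{t.known}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$ with a dominated splitting
$E_f\oplus F_f$, where $F_f$ is uniformly expanded.
\begin{enumerate}
\item[(i)] Almost every ergodic component of a Gibbs $u$-state is a Gibbs
$u$-state. If $f$ is conservative, the normalized volume is one
\cite[\S11.2]{BDV}.
\item[(ii)] If all Gibbs $u$-states have only negative Lyapunov exponents along
$E_f$, then there are finitely many ergodic ones, and their supports are pairwise
disjoint \cite{BV,An,DVY}.
\item[(iii)] If $C^{1+\alpha}$ diffeomorphisms $f_j$ converge to $f$ in the $C^1$
topology, then every accumulation point of Gibbs $u$-states of the $f_j$ is a
Gibbs $u$-state of $f$ \cite{Y}.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.erg}
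Suppose in addition that $f$ is conservative, and that
$\int\log\|Df|_{E_f}\|\,d\mu<0$ for every Gibbs $u$-state $\mu$. Then $f$ is
stably ergodic.
\end{corollary}

\begin{proof}
By~(iii) and the continuity of the splitting, the inequality holds for every
conservative $C^{1+\alpha}$ diffeomorphism that is $C^1$-close to $f$. By~(i)
and~(ii), the volume is then a finite combination of ergodic measures with
disjoint compact supports. These supports cover the connected manifold $M$, so
there is only one.
\end{proof}

On each layer $A$ fix one frame field $U$ of $F$. It is tangent to the fibers, so
it has a complete flow $U^s$. For a compact set $Z\subset M$ define
\[
\Theta_A(Z)=\sup_{x\in A}\ \operatorname{Leb}\{s\in[0,1]:U^s(x)\in Z\}.
\]
By compactness and upper semicontinuity, $\Theta_A(Z_j)\to\Theta_A(Z)$ when compact
sets $Z_j$ decrease to $Z$.

\begin{lemma}\label{l.time}
In the setting of Proposition~\ref{p.dom}, let $C_t$ be a core contained in the
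interior of $\{d_t=\infty\}$, and let $Z$ be compact. For every Gibbs $u$-state of
$f$, the probability that $y_t\in C_t\cap Z$ is at most $\Theta_{A_t}(Z)+o(1)$.
The error is uniform over the states, as $N\to\infty$.
\end{lemma}

\begin{proof}
Take strengths tending to infinity and Gibbs $u$-states such that the laws $\mu_j$
of $y_t$ converge to a measure $\mu$. Let $\alpha_1,\dots,\alpha_p$ be the forms
that vanish on $E$ and are dual to the frame of $F$, with $\alpha_1(U)=1$. Let $Y$
be the field in $F_f$ that projects to $U$ along $E$. For a smooth $\psi$ with
compact support in the interior of $\{d_t=\infty\}$, integration by parts on the
leaves gives
\[
\int Y\psi\,d\mu_j=-\int\psi\,(\dive Y+Y\log\rho)\,d\mu_j .
\]
Here $\dive Y$ is the quotient of $d(\alpha_2\wedge\dots\wedge\alpha_p)$ by
$\alpha_1\wedge\dots\wedge\alpha_p$, evaluated on $F_f$. This quotient vanishes on
$F$, because the frame fields of $F$ commute. By (a) and (c) we obtain
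$\int U\psi\,d\mu=0$. So $\mu$ restricted to $C_t$ is invariant under $U^s$, and
\[
\limsup\mu_j(C_t\cap Z)\leq\mu(C_t\cap Z)\leq\Theta_{A_t}(Z).\qedhere
\]
\end{proof}

The next two lemmas produce sets with small $\Theta$.

\begin{lemma}\label{l.position}
Given finitely many layers $A_i$ and one more layer $A$, there are arbitrarily
small $h\in\cD(M)$ such that $\Theta_{A_i}(h(\partial A))=0$ for all $i$.
\end{lemma}

\begin{proof}
The boundary $\partial A$ is a finite union of compact sets, each contained in a
regular level $\{\varrho=0\}$ of a locally defined function.

Any vector field along a short embedded arc extends to a compactly supported field
of zero divergence. To see this, make the arc the first axis of a conservative
chart. Extend the field $a(x_1)$ by $a(x_1)-a_1'(x_1)x_2\partial_2$, and cut off a
primitive of the associated closed $(n-1)$-form.

By compactness we can therefore find finitely many fields $Y_k$ of zero divergence
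with the following property. Let $h_\lambda$ be the time-one map of
$\sum\lambda_kY_k$. For each piece of $\partial A$ and each field $U$ of one of the
$A_i$, consider the map that sends $(\lambda,x)$ to the $n$-jet at $s=0$ of
\[
s\longmapsto\varrho\big(h_\lambda^{-1}(U^sx)\big).
\]
This map to $\R^{n+1}$ is a submersion in $\lambda$, for small $\lambda$ and
$x\in A_i$ near that piece. Since $x$ has only $n$ coordinates, Sard's theorem
shows that for almost every small $\lambda$ the jet never vanishes. Each orbit of
$U$ then meets $h_\lambda(\partial A)$ at isolated times.
\end{proof}

\begin{lemma}\label{l.pack}
Let $A_i$ be finitely many layers, let $Q\subset M$ be compact, and let $\eps\in(0,1)$.
Suppose that a chart is given around each point of $Q$. There are finitely many
disjoint closed sets $B_k$, each a Euclidean ball in one of these charts, such
that
\[
\Theta_{A_i}\Big(Q\setminus\bigcup\inte B_k'\Big)\leq\eps\quad\text{for all }i.
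\]
Here $B_k'$ is obtained by shrinking $B_k$ about its center by the factor
$1-\eps/4n$. The same holds with cubes in place of balls, after rotating the
charts.
\end{lemma}

\begin{proof}
Choose a $\Z^n$-periodic family of disjoint closed balls, or cubes, in $\R^n$ whose
shrunken copies have density greater than $1-\eps/2$. For $x\in Q$, rotate the
chart so that each of the fields $U$ defined at $x$ has rationally independent
components there. The corresponding linear flows on the torus are uniquely
ergodic. So there is $\ell$ such that every segment of duration $\ell$ in one of
these directions spends a fraction greater than $1-\eps/2$ of its time in the
interiors of the shrunken sets. The same is true for uniformly close curves.

Hence $x$ is the center of a small open ball $O_x$ with the following property. For
all small $r$, every orbit segment of duration $r\ell$ that starts in $O_x$ spends
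such a fraction of its time in the shrunken family scaled by $r$. Also
$\Theta_{A_i}(\partial O_x)=0$ if the ball is small, because the squared distance
to $x$ is strictly convex along the orbits near $x$.

Cover $Q$ by finitely many of these balls $O_1,O_2,\dots$. From the $j$-th scaled
family keep the sets contained in $O_j\setminus\bigcup_{i<j}\overline{O_i}$. The
time that a unit orbit segment spends within distance $O(r)$ of
$\bigcup\partial O_j$ tends to zero uniformly with $r$. Cutting the rest of its
passage through $\bigcup O_j$ into short segments as above gives the bound
$\eps/2+o(1)$.
\end{proof}

We now prepare the contraction of $E$. In each model, call \emph{last} all but one
of the horizontal fields of negative weight. Call \emph{free} all the other frame
fields of $E$ on $V\times W$, and let $q'$ be their number. A last field has weight
at most $-3$. The free fields of one model have total weight
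\[
-m\chi_\nu+m(m-1)\chi_\nu+\chi_\nu=(m-1)^2\chi_\nu\leq-3 .
\]

Fix an order of the free fields and an order of the last fields. For
$j\in\Z/q'\Z$, the \emph{$j$-th ordering} of the frame of $E$ lists the free
fields, cyclically shifted by $j$, and then the last fields. Let $\cF_j$ be the
flag of bundles obtained by adding to $F$ the initial segments of this ordering.
All these bundles are integrable. Indeed, the bracket of two fields that are free
or in $F$ either lies in $F$ or is a multiple of one of them. A bracket involving a
last field is a multiple of that field or of a free one.

\begin{lemma}\label{l.align}
Let $A$ be a layer with cores $C\subset\inte C'$. Let $j\in\Z/q'\Z$ and
$\eps\in(0,1)$. There are finitely many disjoint closed balls $B_k\subset\inte C'$,
closed balls $B_k'\subset\inte B_k$, and a conservative isotopy $(a_s)$ from the
identity, with compact support in $\bigcup\inte B_k$, such that:
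\begin{itemize}
\item $\Theta_A(C\setminus\bigcup\inte B_k')\leq\eps$;
\item near $\bigcup B_k'$, every $a_s$ preserves $F$, and $a_1$ maps $\cF_j$ to
$\cF_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Around $x\in C$ take conservative charts $\psi$ and $\psi'$, with domains in
$\inte C'$, that straighten $\cF_j$ and $\cF_{j+1}$ to the coordinate flag. To make
them conservative we change a coordinate along $F$. Normalize them so that their
coordinate frames at $x$ are the two ordered frames, preceded by that of $F$.
Change the sign of one coordinate of $\psi'$ transverse to $F$, if necessary, so
that the charts have the same orientation.

For $y$ near $x$, the map
\[
a^y=\psi'^{-1}\circ\big(\psi(\cdot)-\psi(y)+\psi'(y)\big)
\]
is conservative, fixes $y$, and maps $\cF_j$ to $\cF_{j+1}$. In the chart $\psi$,
its derivative is as close as we wish to a matrix
$\mathsf R\in\{I\}\times SO(q)$, provided that the domain is small enough.

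Apply Lemma~\ref{l.pack} to these small charts $\psi$, and let $y$ be the center of
a ball $B_k$. Deform $a^y$ to its linear part by rescaling about $y$. Deform that
linear part to $\mathsf R$ by a short path of unimodular matrices preserving $F$,
and then $\mathsf R$ to the identity within $\{I\}\times SO(q)$. We obtain an
isotopy of conservative embeddings that preserve $F$. If the charts were small
enough in terms of $\eps$, they all send a ball slightly larger than $B_k'$ into
$\inte B_k$. Its generating field has zero divergence and is defined on a
topological ball. Cutting off a primitive extends the isotopy, near $B'_k$, to a
conservative one with compact support in $\inte B_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.B}}

If $p>n/2$, apply the theorem to $f_0^{-1}$ and a complement of $F^0$, and take
inverses. So we assume that $p\leq n/2$. Fix an integer $R$ with
$3(R-q)-4qq'\geq9$, and put
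\[
J=q'R+1,\qquad \eta=\frac1{16J+2}.
\]
Let $L$ be given by Lemma~\ref{l.cover}. Put $S=L+J$ and $\eps=\eta/2S^2$.

\smallskip\noindent{\it Step 1: the layers.}
Take a capturing sequence $A_1,\dots,A_L$ with plugs of small diameter. Move these
layers slightly, one after another, by Lemma~\ref{l.position}, so that
$\Theta_{A_s}(\partial A_t)=0$ for $s<t\leq L$. Then enlarge the cores $C_t$ until
the sets
\[
Z_t=A_t\setminus\inte C_t
\]
satisfy $\Theta_{A_s}(Z_t)<\eps$ for $s<t$.

Next apply Lemma~\ref{l.pack} with cubes, $Q=M$, and small conservative charts.
Place a plug in each cube by Lemma~\ref{l.plug}. We obtain a layer $A$, with plugs
of small diameter, and a core $C_{L+1}$ such that
\[
Z_{L+1}=M\setminus\inte C_{L+1}
\]
satisfies $\Theta_{A_s}(Z_{L+1})<\eps$ for $s\leq L$. Put $A_t=A$ for $L<t\leq S$,
and choose cores with $C_t\subset\inte C_{t+1}$ for $L<t<S$.

Fix a small $\delta_0>0$ such that all $\delta_0$-chains are captured. We also
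require that the closed $\delta_0$-neighborhoods $Z_t^+$ of the $Z_t$ satisfy
$\Theta_{A_s}(Z_t^+)<\eps$ for $s<t\leq L+1$. Choose the functions $b_t$ to vanish
near $C_t$ for $t\leq L$. For $t>L$ use a single function $b_t$, vanishing near
$C_S$.

By the definition of a plug and homotopy extension, there are plane fields $\Phi_t$
on $M$, homotopic to $F^0$, that equal $F$ on $A_t$. Extend $E$ from $A_t$ to a
distribution $E_t$ transverse to $\Phi_t$, and make it twisted by
Lemma~\ref{l.generic}. For $t>L$ we use the same $\Phi_t$ and $E_t$ throughout.

\smallskip\noindent{\it Step 2: the transitions.}
For $t\leq L$, Corollary~\ref{c.trans} gives an arbitrarily small $g_t\in\cD(M)$
that makes $\Phi_t$ transverse to $E_{t+1}$. Since $f_0^*\Phi_1$ is homotopic to
$\Phi_S$, it also gives $g_S=f_0h$, with $h$ arbitrarily small, that makes $\Phi_S$
transverse to $E_1$.

For $L<t<S$, apply Lemma~\ref{l.align} to $C_t\subset\inte C_{t+1}$, with $j=t$
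modulo $q'$. Let $G_t=\bigcup\inte B_k'$. The homotopy $a_{1-s}^*\Phi_t$ starts
transverse to $a_1^*E_t$ and ends at $\Phi_t$. It is constant outside a compact
subset of $O=\bigcup(\inte B_k\setminus B_k')$. Corollary~\ref{c.trans} gives a
small $h\in\cD(O)$ such that $g_t=a_1h$ makes $\Phi_t$ transverse to $E_{t+1}$. On
$G_t$ this transition maps $\cF_t$ to $\cF_{t+1}$, and
$g_t(G_t)\subset C_{t+1}$.

Now apply Theorem~\ref{t.paste} with $\ell=2S$. It does not change the transitions
on the sets $G_t$, where the depth is infinite. We take all corrections so small
that the displacements of $g_1,\dots,g_L$ add up to less than $\delta_0$. Then
every orbit has $x_t\in\inte C_t$ for some $t\in\{1,\dots,L\}$.

Choose the strengths $N_t=N$ for $t\leq L$ and $N_t=N^2$ for $t>L$. For large $N$,
Proposition~\ref{p.dom} gives a dominated splitting $E_f\oplus F_f$. The bundle
$F_f$ is transverse to $E_1$, so it is homotopic to $F^0$. The diffeomorphism $f$
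is conservative and isotopic to $f_0$. It is as $C^0$-close to $f_0$ as we wish,
since $S$ was fixed before the diameters of the plugs and the sizes of the
corrections. It remains to verify the hypothesis of Corollary~\ref{c.erg}.

\smallskip\noindent{\it Step 3: most orbits are good.}
Call an orbit \emph{good} if $x_{L+1}\in\inte C_{L+1}$, and $y_t\in G_t$ for all
$L<t<S$. We show that, for large $N$, good orbits have probability at least
$1-\eta$ under every Gibbs $u$-state.

Suppose first that $x_{L+1}\in Z_{L+1}$. Let $s$ be the last index in
$\{1,\dots,L\}$ with $x_s\in\inte C_s$. Let $t\leq L+1$ be the first index after
$s$ with $x_t\in Z_t$. For $s<i<t$ the point $x_i$ lies outside $A_i$, so $H_i$
does not move it. Hence $y_s\in C_s\cap Z_t^+$.

Suppose next that $x_{L+1}\in\inte C_{L+1}$ and that the orbit is not good. At the
first $t>L$ with $y_t\notin G_t$, we have $y_t\in C_t\setminus G_t$.

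There are at most $S^2$ events of these two kinds. By Lemma~\ref{l.time}, each has
probability at most $\eps+o(1)$. Their total probability is thus at most $\eta$ for
large $N$.

\smallskip\noindent{\it Step 4: good orbits contract $E_f$.}
Along a good orbit, the derivative from $y_{L+1}$ to $y_S$ preserves $F$. Write its
action on $TM/F$ using the $t$-th ordering of the frame at the points $x_t$ and
$y_t$. It is a product of $q'R$ steps. Each step is an upper triangular matrix with
entries bounded independently of $N$, followed by a diagonal matrix with entries
$e^{\chi\tau}$. Here $\chi$ runs over the ordered weights, and
$\tau\in[N^2,N^2+1]$ is the constant value of $\tau_t$ at infinite depth.

An entry of the product is a sum over monotone sequences of indices. Such a
sequence changes its value fewer than $q$ times. Group the steps into $R$ blocks of
$q'$ consecutive steps. The index is constant on at least $R-q$ of these blocks.
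Within such a block it either meets each free field once or stays at one last
field, so the weights add up to at most $-3$. In any other block they add up to at
most $4q'$. The norm on $TM/F$ is therefore at most
\[
C\exp\big((-3(R-q)+4qq')\tau\big)\leq Ce^{-9N^2}.
\]
Both $y_{L+1}$ and $y_S$ are deep. By Proposition~\ref{p.dom}(b), the same bound
holds on $E_f$, with another constant.

The map $H_{L+1}$ contributes a factor at most $Ce^{8N^2}$. The remaining maps of
the word contribute $e^{O(N)}$. So
\[
\log\|Df|_{E_f}\|\leq-N^2+O(N)
\]
on good orbits. On all orbits we have the crude bound $8JN^2+O(N)$. By Step 3,
every Gibbs $u$-state $\mu$ satisfies
\[
\int\log\|Df|_{E_f}\|\,d\mu\leq\big(-(1-\eta)+8J\eta\big)N^2+O(N)
=-\tfrac12N^2+O(N).
\]
This is negative for large $N$, and Corollary~\ref{c.erg} shows that $f$ is stably
ergodic.\qed

\subsection{Proof of Theorem~\ref{t.A}}

Theorem~\ref{t.B} shows that (1) implies (3). An ergodic conservative
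diffeomorphism has a dense orbit, so (3) implies (2).

Finally, let $f$ be robustly transitive and isotopic to $f_0$. By the theorem of
Arbieto and Matheus~\cite{AM} recalled in the introduction, $f$ has a dominated
splitting $E_f\oplus F_f$ on all of $M$. Then $(f_0)_*F_f$ is homotopic to
$f_*F_f=F_f$, which gives (1). The last assertion follows from the same theorem and
the case $f_0=\mathrm{id}$.\qed

\begin{remark}
The examples have nonzero Lyapunov exponents almost everywhere: negative along
$E_f$ and positive along $F_f$. The bundle of smaller rank is uniformly hyperbolic.
\end{remark}

\end{document}
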